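\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Soliton resolution without integrability]{Soliton resolution for non-integrable
equations of Korteweg--de Vries and Intermediate Long Wave type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions split into solitary waves in the region $x>\beta t$, for every
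$\beta>0$, for two families of equations that are in general not integrable. The first
consists of the generalized KdV equations whose nonlinearity has a second derivative
uniformly close to a nonzero constant. Here the $H^1$ data are arbitrary. The second
consists of the generalized Intermediate Long Wave equations with a polynomial
nonlinearity beginning with a quadratic term. Here the solution is global and small in
the energy space.

The convergence holds as $t\to+\infty$, not only along a sequence of times. We assume
no spatial decay, no closeness to a multi-soliton and no bound on the number of solitary
waves. In particular, these equations have no breathers moving to the right in the
classes considered.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns real solutions of
\begin{equation}\label{eq}
\pa_tu=\pa_x\big(M_hu-f(u)\big),\qquad u(0)=u_0,\qquad (t,x)\in[0,\infty)\times\R,
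\end{equation}
where $f(0)=f'(0)=0$ and $M_h$ is the Fourier multiplier with symbol
\[
m_h(\xi)=\frac{3}{h^2}\big(h\xi\coth(h\xi)-1\big)\quad(h>0),\qquad m_0(\xi)=\xi^2 .
\]
For $h=0$ this is the generalized Korteweg--de Vries (gKdV) equation. For $h>0$ it is,
after a linear change of variables, the generalized Intermediate Long Wave (gILW)
equation of depth $h$. The choice $f(u)=3u^2$ gives the integrable KdV and ILW
equations. For general $f$ one has the conserved quantities
\begin{equation}\label{cons}
\int u^2\,dx,\qquad \int\Big(\frac12uM_hu-\int_0^uf\Big)dx .
\end{equation}
The solitary waves are the solutions $Q_c(x-ct)$ with
\begin{equation}\label{Qeq}
M_hQ_c+cQ_c=f(Q_c).
\end{equation}
For KdV they are $Q^0_c(x)=\frac c2\sech^2(\sqrt c\,x/2)$, and we write $Q^0=Q^0_1$. In
the settings below, $Q_c$ denotes the even positive solution close to $Q_c^0$ given by
Lemma~\ref{solitons}.

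\medskip
The soliton resolution conjecture predicts that a global solution eventually consists of
solitary waves and radiation. For KdV with decaying data this goes back to Eckhaus and
Schuur \cite{ES}. For the Benjamin--Ono equation it was recently proved by Gassot,
G\'erard and Miller \cite{GGM}; see also \cite{BKV}. These proofs rely on the exact
integrability of the equation. For ILW, see \cite{IS} for small data on long time
intervals and \cite{PWu} for the direct scattering problem.

Without integrability two kinds of results are available. The first concerns solutions
that start near a solitary wave or a sum of decoupled solitary waves
\cite{PW,MM1,MM2,MMT}, and special two-soliton collisions \cite{MM3,MM4,Mi,Mu}. These
collisions are in general inelastic \cite{MM4,Mu}. The second concerns general solutions
in regions that contain no solitary wave. Using virial identities, Mu\~noz and Ponce
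\cite{MP} proved decay near the origin for gKdV equations. Mu\~noz, Ponce and Saut
\cite{MPS} proved decay for ILW in $|x|\lesssim t^b/\log t$ along a sequence of times,
under an $L^1$ assumption, and excluded time periodic solutions for several gILW
equations. We refer to \cite{LP,Mu2} for later work. These results leave open what a
general solution does in the region $x\sim t$, where solitary waves travel and collide.
That is the question treated here.

\medskip
We say that $u$ \emph{resolves into solitary waves} if there are speeds $c_j>0$, forming
an empty, finite or countable family, and $C^1$ functions $x_j(t)$, each defined for large
$t$, such that
\[
\dot x_j(t)\to c_j,\qquad |x_i(t)-x_j(t)|\to\infty\ \ (i\ne j),\qquad
\sum_j\|Q_{c_j}\|_2^2\le\|u_0\|_2^2,
\]
and, for every $\beta>0$,
\begin{equation}\label{res}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{c_j\ge\beta}Q_{c_j}(\cdot-x_j(t))\Big\|_{L^2(x>\beta t)}=0 .
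\end{equation}
The sum in \eqref{res} is finite, because $\|Q_c\|_2^2\approx c^{3/2}$.

\begin{thm}\label{TH1}
There is $\ve_0>0$ with the following property. Let $h=0$ and let $f\in C^\infty(\R)$
satisfy $f(0)=f'(0)=0$ and
\[
\sup_{s\in\R}|f''(s)-6|\le\ve_0 .
\]
Then, for every $u_0\in H^1(\R)$, the solution of \eqref{eq} resolves into solitary waves.
\end{thm}

Here the solution is global and bounded in $H^1$, by \cite{KPV} and \eqref{cons}. The
number $\ve_0$ depends neither on $u_0$ nor on $\beta$.

\begin{thm}\label{TH2}
Let $h>0$ and $f(u)=3u^2+\sum_{k=3}^na_ku^k$ with $a_k\in\R$. There is
$\ve_0=\ve_0(h,f)>0$ such that every solution $u\in C([0,\infty):H^1(\R))$ of \eqref{eq}
with $\|u_0\|_{H^{1/2}}\le\ve_0$ resolves into solitary waves.
\end{thm}

\begin{cor}\label{C1}
Let $h=0$ and let $f$ be smooth, with $f(0)=f'(0)=0$ and $f''(0)\neq0$. Then every
solution of \eqref{eq} with small $H^1$ data resolves into solitary waves.
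\end{cor}

\begin{cor}\label{C2}
Let $u$ be as in one of the three statements above. Suppose that
$u(t+T,x)=u(t,x-\sigma T)$ for some $T,\sigma>0$. Then $u_0$ is zero or a translate of
some $Q_c$.
\end{cor}

\begin{rem}
Small data do not give a linear regime. Every ball of $H^1$ around $0$ contains sums of
arbitrarily many solitary waves, and these interact at leading order. By interpolation,
\eqref{res} also holds in $H^s(x>\beta t)$, for $s<1$ in Theorem~\ref{TH1} and for
$s<1/2$ in Theorem~\ref{TH2}.
\end{rem}

\begin{rem}
The Gardner equation, $f(u)=3u^2+u^3$, has large breathers moving to the right and
arbitrarily small ones moving to the left \cite{Al}. So in Corollary~\ref{C1} the
smallness cannot be dropped, and the remainder need not decay on the whole line.
\end{rem}

\begin{rem}
In Theorem~\ref{TH2} global existence is a hypothesis, as it is in the results of
\cite{MPS} on gILW. The smallness is only required in the energy norm. Nonlinearities
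without a quadratic term, and the generalized Benjamin--Ono equation, are not covered.
\end{rem}

Closeness to KdV gives information only on bounded time intervals. To reach infinite times
we remove the solitary waves one at a time, starting from the right. There are three steps.

\smallskip
(1) The virial functional $\int\Phi u$ of \cite{MP,MPS}, transported along a closed path,
bounds the mass behind the front of the solution. After rescaling, the bound depends only
on the speed of the front and not on the total mass. This is why $\ve_0$ is uniform.

(2) A front that moves at its maximal speed is therefore close to a solution of KdV,
possibly of infinite mass. A Liouville theorem shows that this solution is a soliton.

(3) Since $f$ is essentially convex, whatever lies behind the leading solitary wave pushes
it forward. Either the total push is finite and the wave separates, or a front appears
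which is faster by a fixed factor. The latter can happen only finitely many times.

\smallskip
Several ingredients are borrowed. The weighted mass identity is Kato's \cite{Ka}. Its use
as a monotonicity formula, and the reduction to a Liouville theorem, come from Martel and
Merle \cite{MM1}; see \cite{LM} for $L^2$-compact solutions of KdV. Step (1) is a form of
the test function method \cite{MiP}. Step (2) uses the reflectionless property, as in
Marchenko's work \cite{Ma}. Repulsion between two gKdV solitons appears in
\cite{Mi,MM4}, and step (3) is modelled on Moser's treatment of the finite Toda lattice
\cite{Mo}. We also use the linear decay estimate of Pego and Weinstein \cite{PW}.

\medskip
Section 2 contains the virial estimates, Section 3 the results on KdV, and Section 4 the
analysis of the leading solitary wave. The theorems and corollaries are proved in
Section 5.

\section{Virial estimates behind the front}

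We prove both theorems at once. Case (A) is that of Theorem~\ref{TH1}. Case (B) is that of
Theorem~\ref{TH2}, where we normalize $h=1$. In case (B), \eqref{cons} gives
$\sup_t\|u(t)\|_{H^{1/2}}\lesssim\ve_0$.

Write $f(s)=3s^2+p(s)$, $D=-i\pa_x$ and $\ve=\ve_0^{1/2}$. Unless otherwise stated,
constants do not depend on $\ve$, on the solution or on the scale introduced below. In
case (B) they may depend on $p$. We write $c_0$ for small positive constants and $o(1)$
for quantities that tend to $0$ with $\ve$.

\subsection{Scales and solitary waves}
To work \emph{at scale} $\la$ means to replace a function $r$ by
$\la^{-1}r(\la^{-3/2}t,\la^{-1/2}x)$, the depth $h$ by $h\sqrt\la$, and $f$ by
$\la^{-2}f(\la\,\cdot)$. We keep the same letters for the rescaled objects. Speeds are
divided by $\la$, and masses (squared $L^2$ norms) by $\la^{3/2}$. We allow all $\la>0$
in case (A), and $0<\la\le\ve^2$ in case (B). Thus $h\le\ve$ after rescaling.

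Put $\varpi(s)=\ve$ in case (A) and $\varpi(s)=\ve+|h^2s|+|h^2s|^n$ in case (B). Then
$|p''(s+s')|\lesssim\varpi(s)$ for $|s'|\lesssim1$. Let $v$ be any function in case (A),
or one whose unscaled $H^{1/2}$ norm is $O(\ve)$ in case (B). For $\phi\ge0$ and $k=1,2$,
\begin{equation}\label{small}
h^3\|v\|_2^2\lesssim\ve^2,\qquad
\int\phi\,v^2\varpi(v)^k\lesssim\ve^k\int\phi^\sharp v^2,\qquad
\phi^\sharp(x)=\sup_{|x'-x|\le3h}\phi(x').
\end{equation}
This is trivial in case (A). In case (B) it follows, in the original variables, from
$\int_I|v|^{2+q}\lesssim\|v\|_{H^{1/2}}^q\int_{3I}v^2$ on unit intervals $I$.

Let $\omega_h(\xi)=\xi m_h(\xi)$. For small $h$,
\begin{gather}
|m_h(\xi)-\xi^2|+|h\pa_hm_h(\xi)|\lesssim\frac{h^2|\xi|^4}{(1+h|\xi|)^2}
\qquad(|\im\xi|\le2),\label{sym1}\\
m_h(\xi)\approx\frac{\xi^2}{1+h|\xi|},\qquad
\frac{\im\omega_h(\xi+ia)}a\ge\frac{m_h(\xi)}2-a^2-Ch^2\qquad(\xi\in\R,\ 0<a\le1).
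\label{sym2}
\end{gather}
The last bound follows from Taylor's formula in $a$. Indeed $\omega_h'\ge m_h$ on $\R$,
and $\omega_h'''(\zeta)=6+O(\min(1,h^2|\zeta|^2))$ for $|\im\zeta|\le1$.

\begin{lem}\label{solitons}
At any scale and for $c\in[\frac12,2]$, equation \eqref{Qeq} has an even positive solution
$Q_c$, of class $C^1$ in $c$, with the following properties.
\begin{enumerate}
\item[(i)] $Q_c-Q_c^0$ and $\pa_c(Q_c-Q_c^0)$, multiplied by $\cosh(0.97\sqrt c\,y)$, are
$o(1)$ in $H^2$.
\item[(ii)] $Q_c\approx e^{-s|y|}$ with $s=\sqrt c+o(1)$. Moreover
$|Q_c'|+|Q_c''|\lesssim Q_c$, and $Q_c'\ge Q_c/2$ for $y\le-C$.
\end{enumerate}
\end{lem}

\begin{proof}
By scaling it is enough to take $c=1$ and to differentiate with respect to the scale. Solve
$Q=(M_h+1)^{-1}f(Q)$ among even functions with weight $\cosh(0.97y)$, in $H^2$ in case (A)
and in $H^3$ in case (B). By \eqref{sym1} and \eqref{sym2}, this is a small $C^1$
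perturbation of the problem with $h=0$, $p=0$. The linearization of that problem at $Q^0$
is invertible on even functions. The implicit function theorem gives (i).

In $|\im\xi|\le2$ the symbol $(m_h+1)^{-1}$ has only two poles $\pm is$, which are simple,
with $s=1+o(1)$. Shifting the contour gives $Q=(2+o(1))e^{-s|y|}+O(e^{-3|y|/2})$ for
$|y|\ge1$, with two derivatives. Together with (i) this gives (ii).
\end{proof}

\subsection{Residuals}
A \emph{decomposition of order} $J\ge0$ consists of $C^1$ functions $c_i(t),x_i(t)$,
$1\le i\le J$, defined for large $t$, with the following properties. Each $c_i(t)$ has a
positive limit, and $|x_i-x_l|\to\infty$ for $i\ne l$. Setting, in the original variables,
\[
R_i=Q_{c_i(t)}(\cdot-x_i(t)),\qquad W=\sum_iR_i,\qquad r=u-W,
\]
the function
\begin{equation}\label{G}
G(t)=\sum_i\Big(\int R_ir^2+|\dot c_i|+|\dot x_i-c_i(t)|^2\Big)+\sum_{i<l}\int R_iR_l^2
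\end{equation}
is integrable at infinity and tends to $0$. For $J=0$ we have $r=u$ and $G=0$.

Since $\langle r,R_i\rangle\to0$, we have
\begin{equation}\label{mass}
\|r(t)\|_2^2+\sum_i\|R_i(t)\|_2^2\to\|u_0\|_2^2 .
\end{equation}
In case (B) it follows that $\|r(t)\|_{H^{1/2}}\lesssim\ve_0$ for large $t$, so
\eqref{small} applies to $r$. The \emph{residual} $r$ solves
\begin{equation}\label{req}
\pa_tr=\pa_x(M_hr-f(r))+e,
\end{equation}
where
\[
e=\sum_i\big((\dot x_i-c_i)\pa_xR_i-\dot c_i\pa_cR_i\big)-\pa_x\Gamma,\qquad
\Gamma=f(W+r)-f(r)-\sum_if(R_i).
\]

\begin{lem}\label{errors}
Fix a decomposition and a compact range of scales. There is a constant $C'$, depending on
both, such that at these scales and for large $t$, with $g=C'G$ and
$\|\phi\|_{W^{1,\infty}}\le1$,
\begin{equation}\label{err}
|\langle e,\phi r\rangle|\le g,\qquad |\langle e,\phi\rangle|\le g^{1/2},\qquad
|\langle e,\phi R\rangle|\le\gamma:=g+C'\int WR^2 .
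\end{equation}
Here $R$ is any translate of a $Q_c$ with $c\in[\frac12,2]$.
\end{lem}

\begin{proof}
Write $\Gamma=\big[f(W)-\sum f(R_i)\big]+\Lambda(x,r)$, where
$\Lambda(x,s)=f(W+s)-f(W)-f(s)$. The bracket and its derivative are
$O(\sum_{i<l}R_iR_l)$, and $|\Lambda|+|\pa_x\Lambda|\lesssim W|s|(1+\varpi(s))$. With
$\tilde\Lambda=\int_0^s\Lambda$,
\[
\int\phi r\,\pa_x[\Lambda(x,r)]
=\int\big(\phi\,\pa_x\tilde\Lambda+\phi'\tilde\Lambda-\phi'r\Lambda\big)(x,r).
\]
This is $O(\int Wr^2)$ by \eqref{small}, which also holds in the original variables. In the
other two pairings we move the derivative from $\Lambda$ to the test function. All remaining
terms are bounded by the Cauchy--Schwarz inequality with weight $R_i$. For instance
$\int R_iR_l|r|\le\int R_iR_l^2+\int R_ir^2$.
\end{proof}

From now on $r$ is a residual, and all times exceed a time $T$ so large that
\begin{equation}\label{late}
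\sup_{t\ge T}g+\int_T^\infty g\,dt\le\ve
\end{equation}
at all scales of the chosen range. We set
\[
\M(t,x)=\int_x^\infty r^2(t,x')\,dx',\qquad \varphi_a(y)=\tfrac12(1+\tanh ay).
\]

\subsection{The weighted mass}

\begin{lem}\label{kato}
Let $0<a\le1$ and let $y(t)$ be Lipschitz. Put
\[
S=\sech(a(x-y(t))),\qquad V=Sr,\qquad P=\int\varphi_a(x-y(t))r^2 .
\]
\begin{enumerate}
\item[(i)] If $|\dot y|\le2$ and $\mu=\int S^{1/2}r^2$, then
\[
P'+c_0\|V\|_{H^{1/2}}^2\le C(\mu+\mu^{8/9})(1+P)^{7/9}+Cg .
\]
\item[(ii)] For $\theta>0$ there is $\eta(a,\theta)>0$ such that, if $\ve$ is small,
$\dot y\ge a^2+\theta$ and $\M(t,b)\le\eta(a,\theta)$, then
\[
P'+c_0\|V\|_{H^{1/2}}^2\le C\Big(\int_{x<b+2}S^{1/2}r^2\Big)^4+Cg .
\]
\end{enumerate}
The constants depend on $a$ and $\theta$.
\end{lem}

\begin{proof}
Take $y(t)=0$ at the time considered. Then $r=\cosh(ax)V$, $2\varphi_ar=e^{ax}V$, and
$\pa_xM_h=i\omega_h(D)$ is skew-adjoint. Hence
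\[
2\langle\pa_xM_hr,\varphi_ar\rangle=-\tfrac12\big\langle(\im\omega_h)(D+ia)V,V\big\rangle .
\]
Let $A=\langle M_hV,V\rangle$ and $\tilde r=|r|(1+\varpi(r))$. By \eqref{sym2} and
\eqref{err},
\begin{equation}\label{K0}
\frac2aP'+\frac A2+(\dot y-a^2-Ch^2)\|V\|_2^2\le C\int V^2\tilde r+Cg .
\end{equation}
For $H^1$ solutions the computation is justified by mollification. Note that
$A+\|V\|_2^2\gtrsim\|V\|_{H^{1/2}}^2$.

For (i), H\"older's inequality and \eqref{small} give
$\int V^2\tilde r\lesssim\mu^{2/3}\|V\|_5^{5/3}$. Splitting at $|\xi|=1/h$, the
Gagliardo--Nirenberg inequalities give
\[
\|V\|_5^{5/3}\lesssim\|V\|_2^{7/6}A^{1/4}+\|V\|_2^{2/3}(hA)^{1/2}.
\]
Therefore
\[
C\int V^2\tilde r\le A/4+C\mu^{8/9}\|V\|_2^{14/9}+Ch\mu^{4/3}\|V\|_2^{4/3}.
\]
We conclude with $h\mu^{1/3}\lesssim1$, which follows from \eqref{small}, and
$\|V\|_2^2\le\min(\mu,4P)$.

For (ii), split the cubic term at $x=b+1$. The right part is
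$O(\M(t,b)^{1/2}\|V\|_4^2)$ and is absorbed. The left part is at most
$C(\int_{x<b+2}S^{1/2}r^2)^{2/3}\|V\|_{H^{1/2}}^{5/3}$, and Young's inequality applies.
\end{proof}

The next lemma is step (1). Fix $\chi=\vartheta^4$ with $\vartheta\in C_0^\infty(1,2)$ and
$\int\chi=1$. For $y\le0$ put
\[
\chi_y=\chi(\cdot-y),\qquad \Phi_y(x)=\int_{-\infty}^x(\chi_y-\chi).
\]
Then $\Phi_y$ is nonnegative and compactly supported, and $\Phi_0=0$.

\begin{lem}\label{growth}
Suppose $\M(t,0)\le K$ for $-1\le t\le0$. Then, for $y\le0$,
\begin{equation}\label{half}
\int_{-1/2}^0\int\chi_yr^2\,dx\,dt\le\int\Phi_yr(0)\,dx+C_K(1+y^2).
\end{equation}
If $\M(t,0)\le K$ for $|t|\le1$, then for $y\le0$ and $d\ge1$,
\begin{equation}\label{loop}
\int_{-1/2}^{1/2}\int\chi_yr^2\,dx\,dt\le C_K(1+y^2),\qquad \M(0,-d)\le C_Kd^9 .
\end{equation}
\end{lem}

\begin{proof}
Along a path $y(t)\le0$,
\[
\frac d{dt}\int\Phi_yr=\int(\chi_y-\chi)(f(r)-M_hr)-\dot y\int\chi_yr+\langle e,\Phi_y\rangle .
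\]
Since $\chi^\sharp\lesssim\chi+h^4$, \eqref{small} gives
$\int\chi_yf(r)\ge2\int\chi_yr^2-C$. Since $|\chi''|^2\lesssim\chi$, \eqref{sym1} gives
\[
\Big|\int\chi_yM_hr\Big|\lesssim\Big(\int\chi_yr^2\Big)^{1/2}+h^2\|r\|_2,
\]
and the last term is bounded by \eqref{small}. The terms containing $\chi$ are $O(1+K)$.
Hence
\[
\frac d{dt}\int\Phi_yr\ge\int\chi_yr^2-C(1+K+\dot y^2).
\]
Let the path go linearly from $0$ to $y$ during $[-1,-\frac12]$ and then stay at $y$. This
gives \eqref{half}. Let it return linearly to $0$ during $[\frac12,1]$. Both boundary terms
then vanish, and we get the first bound in \eqref{loop}.

Now use Lemma~\ref{kato}(i) with $a=1$ and $y(t)=-d$. The bound just proved gives
$\int_{-1/2}^0\mu\,dt\lesssim d^2$, and $P(t)\lesssim d^3$ for some $t\in[-\frac12,0]$.
Integrating from that time, $(1+P(0))^{2/9}\lesssim d^2$.
\end{proof}

\begin{lem}\label{tail}
Let $\frac14\le a<1$, $\theta>0$ and $\ve$ be small. Let $b(t)$ be Lipschitz on
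$[t_0,t_1]$ with
\[
\dot b\ge a^2+2\theta,\qquad \M(t,b(t))\le\eta(a,\theta),\qquad
\M(t,b(t)-d)\le Ke^{d/20}\quad(d\ge0).
\]
Then, for $y\ge0$ and with $C=C(a,\theta,K)$,
\begin{align}
\M(t_1,b(t_1)+y)&\le2\M(t_0,b(t_0))+Ce^{-2ay}+C\ve,\label{T1}\\
\M(t_1,b(t_1)+4y)&\le\M(t_0,b(t_0)+y)+Ce^{-y/2}+C\int_{t_0}^{t_1}g .\label{T2}
\end{align}
\end{lem}

\begin{proof}
Apply Lemma~\ref{kato}(ii) along $b(t)+y+\theta(t_1-t)$. Since $a/2>1/20$, the fourth
power there is $O(e^{-2a(y+\theta(t_1-t))})$. Hence
\[
\int\varphi_a(x-b(t_1)-y)r^2(t_1)\le\int\varphi_a(x-b(t_0)-y)r^2(t_0)
+Ce^{-2ay}+C\int_{t_0}^{t_1}g .
\]
For $0\le y'\le y$, the first term on the right is at most
$\M(t_0,b(t_0)+y')+Ce^{-2a(y-y')}$. Taking $y'=0$ gives \eqref{T1}. Replacing $(y,y')$ by
$(2y,y)$ gives \eqref{T2}.
\end{proof}

Fix $\eta\in(0,\frac18)$ with $8\eta\le\eta(\frac14,\frac18)$. A \emph{barrier} is a
Lipschitz function $b$ with $\frac12\le\dot b\le5$ and $\M(t,b(t))\le8\eta$. Suppose that
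$b$ is a barrier on $[t_0,\infty)$ and that $\M(t,b(t_0))\le K$ on $[t_0-1,t_0]$. Then
Lemma~\ref{growth} gives
\begin{equation}\label{poly}
\M(t,b(t)-d)\le C_K(1+d)^9\qquad(t\ge t_0,\ d\ge0),
\end{equation}
with a constant independent of $K$ for $t\ge t_0+1$. So Lemma~\ref{tail} applies with
$a=\frac14$.

By a \emph{weak solution of KdV} on a time interval $I$ we mean a function
$w\in L^\infty_{loc}(I:L^2_{loc})$, weakly continuous in time, such that
$w_t+w_{xxx}+6ww_x=0$ in the sense of distributions.

\begin{lem}\label{compact}
Let $r_n$ be rescaled residuals with $\ve_n\to0$. Suppose $\M_n(t,-d)\le Cd^9$ for
$d\ge1$, locally uniformly in $t\in I$. Then a subsequence converges to a weak solution $w$
of KdV, strongly in $L^2_{loc}(I\times\R)$, and weakly in $L^2_{loc}(\R)$ at every time.
\end{lem}

\begin{proof}
By Lemma~\ref{kato}(i), $r_n$ is locally bounded in $L^2_tH^{1/2}_x$. When tested against a
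function in $C_0^\infty(\R)$, the terms $e_n$, $\pa_xp_n(r_n)$ and
$\pa_x(M_{h_n}-D^2)r_n$ tend to $0$ locally uniformly in time, by \eqref{err},
\eqref{small} and \eqref{sym1}. So these pairings of $r_n$ are locally equi-Lipschitz in
time. The Aubin--Lions lemma concludes the proof.
\end{proof}

\section{Two results on the KdV equation}

Let $w$ be a weak solution of KdV and $\LL(t)=-\pa_x^2-w(t)$. The Lax pair is
\begin{equation}\label{lax}
\LL\psi=z\psi,\qquad \mathcal T\psi:=\psi_t+\psi_{xxx}+3(w-z)\psi_x=0 .
\end{equation}
Our limits may have infinite mass, so we first check that it can still be used.

\begin{lem}\label{laxlem}
Let $z\in\mathbb C$. Every solution of $\LL(t_0)\psi=z\psi$ extends to a solution of
\eqref{lax} on $I\times\R$, continuous in time with values in $C^1_{loc}$. It satisfies
\begin{equation}\label{flux}
\pa_t|\psi|^2+\pa_xj=0,\qquad j=\pa_x^2|\psi|^2-6|\psi_x|^2-6(\re z)|\psi|^2 .
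\end{equation}
If $\phi=\cos^6x$ on $[-\frac\pi2,\frac\pi2]$ and $\phi=0$ elsewhere, then
\begin{equation}\label{sign}
\int\phi j\le(12-6\re z)\int\phi|\psi|^2,
\end{equation}
and the same holds for all translates of $\phi$.
\end{lem}

\begin{proof}
Let $w_n$ be spatial mollifications of $w$. They solve KdV with a right-hand side
$\pa_xq_n$, where $q_n(t)\to0$ in $L^1_{loc}$, boundedly in $t$. For a time-dependent
family of solutions of $\LL_n\psi=z\psi$, a direct computation gives
$(\LL_n-z)\mathcal T_n\psi=(\pa_xq_n)\psi$.

Near a given time, choose $\chi_1,\chi_2\in C_0^\infty$ such that
$\psi\mapsto(\int\chi_i\psi)_i$ is an isomorphism on the space of solutions. Let $\Psi_n$ be
the dual basis. Variation of constants and one integration by parts give
$\mathcal T_n\Psi_n=\Psi_nA_n(t)$ plus a term that tends to $0$ boundedly, where $A_n$ is a
$2\times2$ matrix. Pairing with $\chi_i$ removes the time derivative and shows that $A_n$
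converges boundedly. Hence $\mathcal T\Psi=\Psi A(t)$ with $A\in L^\infty$. Solving a linear
ODE in time gives the extension.

We have $\psi\in L^\infty_{loc}H^2_{loc}$. Multiplying $\mathcal T\psi=0$ by $\bar\psi$ and
using $w\bar\psi=-\bar\psi_{xx}-\bar z\bar\psi$ gives \eqref{flux}. Finally, with
$k=\cos^3x$,
\[
\int6\phi|\psi_x|^2-\phi''|\psi|^2=\int_{-\pi/2}^{\pi/2}6|(k\psi)_x|^2+(4kk''-2k'^2)|\psi|^2,
\]
and $4kk''-2k'^2=6\cos^4x\sin^2x-12\phi$. This proves \eqref{sign}.
\end{proof}

The first result says that the future speed of the front bounds the spectrum.

\begin{lem}\label{spectrum}
For $\zeta>0$ there is $\rho(\zeta)>0$ with the following property. Let $\nu\in[1,2]$ and
let $w$ be a weak solution on $[0,\infty)$. Suppose that, for some $K$ and $x_0$,
\[
\int_{-d}^\infty w^2(0)\le Kd^9\quad(d\ge1),\qquad
\int_{x_0+\nu t}^\infty w^2(t)\le\rho(\zeta)\quad(t\ge0).
\]
Then $\LL(0)\ge-(\nu+\zeta)/4$ on $C_0^\infty(\R)$.
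\end{lem}

\begin{proof}
Suppose that this fails for some $\chi_0\in C_0^\infty$. For large $d$, let $\LL_d$ be
$\LL(0)$ on $(-d,\infty)$ with the Dirichlet condition. The norm $\|\LL_d\chi_0\|_2$ does
not depend on $d$. So there is a compact interval $J\subset(-\infty,-(\nu+\zeta)/4]$ with
$\|1_J(\LL_d)\chi_0\|_2\ge c>0$, where $J$ and $c$ are independent of $d$. By the
Lieb--Thirring inequality, $\LL_d$ has $O(d^9)$ eigenvalues in $J$. Hence it has a real
normalized eigenfunction $\psi$, with eigenvalue $z=-\kappa^2\in J$, such that
$|\langle\psi,\chi_0\rangle|\gtrsim d^{-9/2}$. Extend $\psi$ to a solution of \eqref{lax}.

Rescale so that $\kappa=1$. Since $\kappa\ge\frac12$, the mass to the right of
$x_0+\nu t$ is now at most $8\rho$, and $4-\nu\ge\zeta'$ for some $\zeta'(\zeta)>0$. As
$\kappa$ stays in a compact set, the bounds in terms of $d$ change only by constants.

Put $y=x-x_0-2-\nu t$. Let $A(t),B(t)$ be the pairings of $\psi$ with two test functions
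of $y$, supported in $(-2,2)$ and dual to $e^{-y},e^y$. The ODE gives
\[
\psi=Ae^{-y}+Be^y+O\big(\sqrt\rho\,(|A|+|B|)\big)\quad\text{in }C^1(|y|\le2).
\]
The equation $\mathcal T\psi=0$ then gives
\[
A'=(4-\nu)A+O\big(\sqrt\rho\,(|A|+|B|)\big),\qquad
B'=-(4-\nu)B+O\big(\sqrt\rho\,(|A|+|B|)\big).
\]
Since $\psi(0)$ is square integrable at $+\infty$, we have
$|B(0)|\lesssim\sqrt\rho\,|A(0)|$. Fix $\theta\ll\zeta'$ and then take $\rho$ small. The
cone $|B|\le\theta|A|$ is invariant, so
\begin{equation}\label{grow}
|A(t)|\ge|A(0)|e^{\zeta't/2}\gtrsim d^{-9/2}e^{\zeta't/2}.
\end{equation}
For $\psi=e^{-y}$ we have $j=4\psi^2$. Therefore, in the cone,
$\int\phi(y)(j-\nu\psi^2)\ge c\,\zeta'A^2$.

Let $\Theta$ be the primitive of $\phi(x+\frac d2-18t)-\phi(y)$ that vanishes at $-\infty$.
It is nonnegative for $0\le t\le d/100$. By \eqref{flux} and \eqref{sign},
$\frac d{dt}\int\Theta\psi^2\le-c\,\zeta'A^2$. Hence $\int_0^{d/100}A^2dt$ is bounded
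independently of $d$. This contradicts \eqref{grow}.
\end{proof}

The second result is the Liouville theorem.

\begin{prop}\label{liouville}
Let $w$ be a weak solution on $\R$. Suppose that $\int_{-d}^\infty w^2(t)\le K(t)d^9$ for
$d\ge1$, and that for every $a<1$,
\begin{equation}\label{decay}
\int_{t+y}^\infty w^2(t)\le C_ae^{-2ay}\qquad(t\in\R,\ y\ge0).
\end{equation}
Then $w=0$ or $w=Q^0(x-t-x_\infty)$ for some $x_\infty\in\R$.
\end{prop}

\begin{proof}
By Lemma~\ref{spectrum}, $\LL(t)\ge-\frac14$ for every $t$. A semibounded operator of this
form is in the limit point case at both ends (see \cite{CG}). So $\LL(t)$ is essentially
self-adjoint, with spectrum in $[-\frac14,\infty)$.

By \eqref{decay}, the Volterra equation defines Jost solutions $\psi_k$ of
$\LL\psi=k^2\psi$, analytic in $|\im k|<\frac12$. For $2|\im k|<a<1$ and $x\ge t$,
\[
\psi_k=e^{ikx+4ik^3t}\big(1+O(e^{-a(x-t)})\big),
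\]
and the same holds after one derivative in $x$. For $k\ne0$ the functions $\psi_{\pm k}$
solve \eqref{lax}. To see this, write a solution of \eqref{lax} as
$C_1(t)\psi_k+C_2(t)\psi_{-k}$. Test $\mathcal T\psi=0$ against a bump centered at $x$,
integrate in time, and let $x\to+\infty$. The exponentials solve the equation with $w=0$,
and the errors are $o(e^{-|\im k|x})$. Hence $C_1$ and $C_2$ are constant.

\smallskip
\emph{Absence of reflection.} Let $k=\alpha+i\beta$ with $\alpha>0$, $0<\beta<\frac12$ and
$\re k^2>2$. Put $z=k^2$, $\psi=\psi_{-k}$ and
\[
n=-\im(\bar\psi\psi_x)/\im z .
\]
Then $n_x=|\psi|^2$. By \eqref{flux}, $n_t+j$ depends only on $t$. It vanishes for the pure
exponential, where $n=|\psi|^2/(2\beta)$ and $-j=(12\alpha^2-4\beta^2)|\psi|^2$. Letting
$x\to+\infty$, we get $n_t=-j$.

By \eqref{sign}, $\int\phi(x-x')n\,dx$ is nondecreasing in time for each $x'$. It is
positive as $t\to-\infty$, by the asymptotics of $\psi$. Hence it is always positive. Since
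$n$ increases in $x$, it follows that $n>0$. Thus $\psi_{-k}(t)$ is square integrable at
$-\infty$ for every $t$.

\smallskip
\emph{The Green function.} Fix $t$ and $x$, and let $\mathcal G(z)$ be the diagonal Green
function of $\LL(t)$ at $x$. For the values of $k$ just considered,
\[
-2ik\,\mathcal G(k^2)=\psi_k\psi_{-k}.
\]
The left side is analytic in $\{\im k>0\}\setminus i(0,\frac12]$. The right side is even
and analytic in $|\im k|<\frac12$. Both are real for purely imaginary $k$. By continuation
and reflection they define one function $H(z)$, analytic in
$\mathbb C\setminus\{-\frac14\}$.

Since $\mathcal G$ is a Herglotz function, the singularity at $-\frac14$ is at most a simple
pole, and $H$ grows at most polynomially in $\im k\ge\frac14$. The Volterra equation gives
$H\to1$ as $k\to\infty$ in $|\im k|\le\frac14$. Therefore
\[
H=1+\frac{\mathcal A(x)}{z+\frac14}.
\]
As a product of two solutions, $H$ satisfies $H'''+4(w+z)H'+2w'H=0$ in the variable $x$.
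Comparing powers of $z$ and using the decay at $+\infty$, we get $\mathcal A=-w/2$ and
$w''+3w^2=w$. So each $w(t)$ is zero or a translate of $Q^0$. The KdV equation then reads
$w_t+w_x=0$.
\end{proof}

\section{The leading solitary wave}

Work at a fixed scale. Suppose that $r(t)$ is close to a translate of $Q^0$ in $L^2$ with
the correspondingly translated weight $\varphi_{1/40}$. This weight behaves like $e^{y/20}$
on the left and like $1$ on the right. The implicit function theorem gives $C^1$ parameters
$c(t),x(t)$ such that
\begin{equation}\label{orth}
r(t,x(t)+y)=Q(y)+v(t,y),\qquad Q=Q_{c(t)},\qquad \langle v,Q\rangle=\langle v,Q'\rangle=0 .
\end{equation}
Put
\[
R=Q(\cdot-x(t)),\qquad \N(t)=\int\varphi_{1/40}\,v^2,\qquad F(t)=\int Qv^2 .
\]
We consider time intervals $I$, starting at a time $t_*\ge T$, on which
\begin{equation}\label{boot}
|c(t)-1|\le\eta_1,\qquad\N(t)\le\eta_1^2 ,
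\end{equation}
where $\eta_1$ is a small constant. Then $e^{-1.05|y|}\lesssim Q\lesssim e^{-0.95|y|}$ and
$|\pa_cQ|\lesssim e^{-0.95|y|}$. Estimate \eqref{small} applies to $v$.

With $L=M_h+c-f'(Q)$ and $N=f(Q+v)-f(Q)-f'(Q)v$, equation \eqref{req} becomes
\begin{equation}\label{veq}
v_t=\pa_y(Lv-N)+(\dot x-c)(Q'+v_y)-\dot c\,\pa_cQ+e .
\end{equation}
Here $|N-3v^2|\lesssim v^2\varpi(v)$. We differentiate the orthogonality conditions and use
$LQ'=0$ and $LQ''=f''(Q)Q'^2$. This gives
\begin{gather}
\dot c\,\big(\langle\pa_cQ,Q\rangle-\langle v,\pa_cQ\rangle\big)
=\langle N,Q'\rangle+\langle e,R\rangle,\label{force}\\
|\dot c|\lesssim F+\gamma,\qquad |\dot x-c|\lesssim\int Q|v|+F+\gamma .\label{mod}
\end{gather}
The factor of $\dot c$ in \eqref{force} is close to $\frac12$. By \eqref{err}, the bounds
\eqref{mod} also hold with $g^{1/2}$ in place of $\gamma$. In particular
$|\dot x-1|\lesssim\eta_1+o(1)$.

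\begin{lem}\label{gamma}
If $T$ is large enough, depending on the decomposition and the range of scales, then
$\sup_I\gamma+\int_I\gamma\,dt\le2\ve$. If $I$ is unbounded, then $\gamma(t)\to0$ and
$|x_i(t)-x(t)|\to\infty$ for each $i\le J$.
\end{lem}

\begin{proof}
In this proof constants may depend on the decomposition. Since $r$ has mass $\gtrsim1$ near
$x(t)$,
\[
R_i(t,x(t))\lesssim\int R_ir^2\lesssim g .
\]
So $|x_i-x|$ is large on $I$ if $T$ is large, and it tends to infinity if $I$ is unbounded.

Suppose that the limiting speed of $R_i$ is at most $2$. Then $R^2$ decays strictly faster
than $R_i$, so $\int R_iR^2\lesssim R_i(t,x(t))\lesssim g$. Suppose that it exceeds $2$.
Then $\dot x_i-\dot x\ge\frac12$, and $\int R_iR^2$ is exponentially small in $|x_i-x|$. In
both cases the supremum and the integral of $\int R_iR^2$ over $I$ tend to $0$ as
$T\to\infty$.
\end{proof}

From now on $T$ is chosen as in Lemma~\ref{gamma}. Lemma~\ref{kato} applies to $v$, with a
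weight $\varphi$ that moves with $x(t)$, provided that $Cg$ is replaced by a multiple of
\begin{equation}\label{extra}
\int(\varphi+\varphi')Qv^2+|\dot x-c|\int\varphi Q|v|
+|\dot c|\int\varphi|\pa_cQ||v|+\gamma\|\varphi\|_{W^{1,\infty}} .
\end{equation}
Indeed, the term $\pa_y(f(Q+v)-f(Q)-f(v))$ is integrated by parts as in Lemma~\ref{errors},
and $\langle e,\varphi v\rangle=\langle e,\varphi r\rangle-\langle e,\varphi R\rangle$.

\medskip
We use the following result of Pego and Weinstein \cite[Theorems 3.1 and 4.2]{PW}. Let
$0<a<1/\sqrt3$ and
\[
\mathcal A_a=e^{ay}\pa_y(-\pa_y^2+1-6Q^0)e^{-ay}.
\]
The generalized kernel of $\mathcal A_a$ in $L^2$ is spanned by $e^{ay}(Q^0)'$ and
$e^{ay}\pa_cQ_c^0|_{c=1}$. If $\Pi$ is the complementary spectral projection, then
\begin{equation}\label{PWe}
\|e^{t\mathcal A_a}\Pi\|_{L^2\to L^2}\le Ce^{-c_0t}\qquad(t\ge0).
\end{equation}
The same bound holds in $H^{-6}$, because the square of a resolvent of $\mathcal A_a$ is an
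isomorphism from $H^{-6}$ onto $L^2$.

The next proposition is step (3). Nothing is assumed about the part of $r$ behind the
solitary wave, apart from \eqref{boot}.

\begin{prop}\label{trap}
There are $\eta_1,C_1,C_2>0$ such that, if $\ve$ is small and \eqref{boot} holds on
$[t_*,t]$, then
\begin{equation}\label{push}
\int_{t_*}^tF\,dt'+\int_{y>0}v^2(t)\le C_1\big(c(t)-c(t_*)\big)+C_2\big(\N(t_*)+\ve\big).
\end{equation}
\end{prop}

\begin{proof}
We choose a large number $B_1$, and then $\eta_1$. Constants are independent of $B_1$ unless
indicated.

\smallskip
\emph{Step 1. Weighted mass.} Define
\begin{gather*}
\varphi(y)=e^{3B_1/2}\int_0^\infty e^{-s/4}\varphi_{3/4}(y-B_1-s)\,ds,\\
\mathcal D=e^{3B_1/2}\int_0^\infty e^{-s/4}
\big\|\sech\big(\tfrac34(y-B_1-s)\big)v\big\|_{H^{1/2}}^2\,ds .
\end{gather*}
Then $\varphi'\approx e^{3y/2}$ for $y\le B_1$, and
$\varphi'\approx e^{3B_1/2-(y-B_1)/4}$ for $y\ge B_1$. We have
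$\mathcal D\gtrsim\int\varphi'v^2$. Also $\mathcal D$ controls the $H^{1/2}$ norm of $v$ on
any fixed bounded interval, uniformly for large $B_1$.

Apply Lemma~\ref{kato}(ii) to $v$, with $a=\frac34$ and $b=-1$, for each $s$. Then integrate
in $s$. The fourth powers contribute a multiple of
\[
\Big(\int_{y<1}e^{3y/8}v^2\Big)^4\le\int_{y<1}e^{1.05y}v^2\,
\Big(\int_{y<1}e^{0.15y}v^2\Big)^3\lesssim\eta_1^6F .
\]
To bound \eqref{extra}, observe that $\varphi Q\lesssim\varphi'e^{-|y|/2}$. Observe also that
$Q^2/\varphi'$ and $\varphi^2e^{-1.9|y|}/\varphi'$ are bounded by $Ce^{-|y|/4}$. We use
\eqref{mod} and $F\lesssim\eta_1^2$. For some fixed $Y$, the parts with $|y|>Y$ are absorbed
by $\mathcal D$, and we get
\[
\frac d{dt}\int\varphi v^2+c_0\mathcal D\le C\int_{|y|<Y}v^2+C\eta_1^2F+C_{B_1}\gamma .
\]
Let $a=0.55<1/\sqrt3$ and $Z=e^{ay}\chi_1v$. Here $\chi_1$ is a fixed smooth cutoff,
translated so that it equals $1$ for $y\le B_1$ and $0$ for $y\ge B_1+1$. Interpolating
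between $H^{1/2}$ and $H^{-6}$,
\begin{equation}\label{S1}
\frac d{dt}\int\varphi v^2+c_0\mathcal D\le C\|Z\|_{H^{-6}}^2+C\eta_1^2F+C_{B_1}\gamma .
\end{equation}

\emph{Step 2. Linear decay.} Put $E=(F+\mathcal D)^{1/2}$ and
$\theta=e^{-B_1/5}+\eta_1+o(1)$. Since $2a>1.05$, we have
$\|e^{ay}v\|_{L^2(y<B_1+2)}\lesssim E$. We claim that
\begin{equation}\label{Zeq}
Z_t=\mathcal A_aZ+(\dot x-c)e^{ay}(Q^0)'+\mathcal S,\qquad
\|\mathcal S\|_{H^{-6}}\le C\theta E+C_{B_1}\gamma^{1/2}.
\end{equation}
We go through the terms that come from \eqref{veq}.
\begin{itemize}
\item The commutator with $\chi_1$ is
$O(e^{aB_1}\|v\|_{L^2(B_1,B_1+1)})=O(e^{-B_1/5}E)$.
\item For $\pa_y(M_h-D^2)v$, split $v$ at $B_1$. Conjugate by $e^{ay}$ for the left piece
and by $e^{-y}$ for the right piece. By \eqref{sym1} the result is $O(h^2E)$.
\item The terms containing $(c-1)v_y$, $(\dot x-c)v_y$ and $\pa_y((f'(Q)-6Q^0)v)$ are
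$O(\theta E)$.
\item By \eqref{mod}, the terms $\dot c\,\chi_1\pa_cQ$ and $(\dot x-c)(\chi_1Q'-(Q^0)')$
contribute $O(\theta E+\gamma)$. By \eqref{err}, $e$ contributes $O_{B_1}(g^{1/2})$.
\item For the nonlinear term we use $L^1\subset H^{-1}$ and
\[
\|e^{ay}\chi_1N\|_1\lesssim\int_{y<B_1+2}e^{ay}v^2\lesssim\eta_1E .
\]
On $y>0$ this follows from the Cauchy--Schwarz inequality and \eqref{boot}. On $y<0$ it
follows from
\[
\int_{y<0}e^{0.55y}v^2\le\Big(\int_{y<0}e^{1.05y}v^2\Big)^{1/2}
\Big(\int_{y<0}e^{0.05y}v^2\Big)^{1/2}.
\]
\end{itemize}
This proves \eqref{Zeq}.

The projection $\Pi$ annihilates $e^{ay}(Q^0)'$, so \eqref{PWe} controls $\Pi Z$. By
\eqref{orth}, the pairings of $Z$ with the Schwartz functions $e^{-ay}Q^0$ and
$e^{-ay}(Q^0)'$ are $O(\theta E)$. These two functionals are independent on the generalized
kernel. Hence $\|Z\|_{H^{-6}}\lesssim\|\Pi Z\|_{H^{-6}}+\theta E$. Duhamel's formula now
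gives
\[
\int_{t_*}^t\|Z\|_{H^{-6}}^2\le C\theta^2\int_{t_*}^t(F+\mathcal D)+C_{B_1}(\N(t_*)+\ve).
\]
Insert this in \eqref{S1}. For small $\theta$,
\begin{equation}\label{S2}
\int\varphi v^2(t)+\int_{t_*}^t\mathcal D\le C\theta^2\int_{t_*}^tF+C_{B_1}(\N(t_*)+\ve).
\end{equation}

\emph{Step 3. The sign of the force.} We have $Q'\ge Q/2$ for $y\le-C$, and
$Q\lesssim\varphi'$ for $y\ge-C$. By \eqref{small},
\[
\langle N,Q'\rangle\ge3\int Q'v^2-C\ve F\ge F-C\mathcal D .
\]
So \eqref{force} gives $\dot c\ge c_0F-C\mathcal D-C\gamma$. Integrate in time and use
\eqref{S2} with $\theta$ small. This proves \eqref{push}.
\end{proof}

\section{Proof of Theorems \ref{TH1} and \ref{TH2}}

At a given scale, we call $(t_*,x_*)$ a \emph{$\delta$-front} if
\begin{equation}\label{front}
\int\varphi_{1/40}(y)\big(r(t_*,x_*+y)-Q^0(y)\big)^2dy\le\delta^2,\qquad
\M(t,x_*)\le K_0\quad(t_*-1\le t\le t_*).
\end{equation}
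The constant $K_0\ge1$ is fixed in the next proof and does not depend on $\delta$.

All scales that occur below satisfy $\la_0\le\la\lesssim\|u_0\|_2^{4/3}$ for a fixed
$\la_0>0$. The upper bound holds because $r$ has mass $\gtrsim\la^{3/2}$ at each scale that
we select. In case (B) these scales are therefore allowed. We choose $T$ for this range.

\subsection{Formation of a front}

\begin{prop}\label{form}
For $\delta>0$ there are $\delta_0,L_0>0$ such that the following holds for small $\ve$.
Suppose that, at some scale,
\begin{equation}\label{clean}
\M_0:=\M(t_0,x_0)\le\delta_0,\qquad \M(t,x_0)\le K_0\quad(t_0-1\le t\le t_0).
\end{equation}
Then one of the following holds.
\begin{enumerate}
\item[(a)] $\M(t,x_0+L_0+t-t_0)\le\eta$ for all $t\ge t_0$.
\item[(b)] At a scale at least as large, there is a $\delta$-front $(t_*,x_*)$, later than
$t_0$, such that
\begin{equation}\label{far}
\M(t_*,x_*+y)\le\M_0+Ce^{-y/8}+C\ve\qquad(y\ge C).
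\end{equation}
The constant $C$ does not depend on $\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples with $\delta_0\to0$,
$L_0\to\infty$ and $\ve\to0$. We omit the index and take $t_0=x_0=0$.

\smallskip
\emph{Step 1. Choice of the scale.} Consider the set of $c\ge1$ such that
\[
\M(t,L_0c^{-1/2}+ct)>\eta c^{3/2}\quad\text{for some }t\ge0 .
\]
It contains $1$ because (a) fails, and it is bounded because the mass is finite. Rescale so
that its supremum becomes $1$. Both bounds in \eqref{clean} persist, and $\M(0,0)\le\M_0$.
By the choice of the scale, $L_0+t$ and $L_0/2+4t$ are barriers on $[0,\infty)$.

Put $X(t)=\inf\{x:\M(t,x)\le\eta/2\}$, which may equal $-\infty$. By \eqref{poly} and
\eqref{T1},
\[
X(t)\le\min(L_0+t,\ L_0/2+4t)+C .
\]
Let $\zeta=L_0^{-1/2}$. The definition of the supremum gives a time $t'$ with
$X(t')\ge L_0+(1-\zeta/2)t'$. Comparing with the second barrier, $t'\ge L_0/10$.

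\smallskip
\emph{Step 2. Choice of the time.} Choose $\bar t\ge0$ at which
$X(t)-L_0-t-\zeta|t-t'|$ is within $1$ of its supremum over $t\ge0$. The supremum is at
least $-\zeta t'/2$. Hence $\zeta|\bar t-t'|\le\zeta t'/2+C$, and so $\bar t\to\infty$. Set
\[
b(t)=X(\bar t)+1+(t-\bar t)+\zeta|t-\bar t| .
\]
The triangle inequality gives $X(t)\le b(t)$ for $t\ge0$, and also $b(0)\ge L_0$. So $b$ is
a barrier, and \eqref{poly} and Lemma~\ref{tail} apply to it.

Fix $a\in[\frac14,1)$. By \eqref{T1} with exponent $\frac14$, a fixed translate of $b$
satisfies the smallness hypothesis of Lemma~\ref{tail} for the exponent $a$. Therefore, far
enough along the sequence,
\begin{equation}\label{tight}
\M(t,b(t)+y)\le C_a(\delta_0+\ve+e^{-2ay})\qquad(t,y\ge0).
\end{equation}

\emph{Step 3. The limit.} Move $(\bar t,X(\bar t))$ to the origin. By Lemma~\ref{compact},
a subsequence converges to a weak solution $w$ of KdV on $\R$. By \eqref{poly} and
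\eqref{tight}, $w$ satisfies the hypotheses of Proposition~\ref{liouville}.

The quantity $P(t)=\int\varphi_1r^2$ satisfies $P(0)\ge\eta/4$. By Lemma~\ref{kato}(i) and
\eqref{poly}, $P'\le C$ on $[-1,0]$. Hence $P\ge\eta/8$ on an interval $[-c_0,0]$. Along a
further subsequence, $r(t)\to w(t)$ strongly in $L^2_{loc}$ for almost every $t$. By
\eqref{poly} and \eqref{tight}, this convergence also holds with the weights $\varphi_1$ and
$\varphi_{1/40}$. So $w\ne0$, and $w=Q^0(x-t-x_\infty)$ with $x_\infty\ge-C$.

Take a time $t_*\in(-1,0)$ of strong convergence and put $x_*=t_*+x_\infty$. The first
condition in \eqref{front} holds far enough along the sequence. The second follows from
\eqref{poly} and $x_\infty\ge-C$, and this defines $K_0$. There is no circularity: the times
used in this step are far from $t_0$, so their constants in \eqref{poly} do not depend on
the bound in \eqref{clean}. Finally \eqref{T2} gives \eqref{far}. Thus (b) holds, which is a
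contradiction.
\end{proof}

\subsection{A front either persists or is replaced by a faster one}
We now fix the remaining constants, in this order.
\begin{enumerate}
\item A number $\delta_1\ll\eta_1$, determined in the next proof.
\item A number $\delta\ll\delta_1$.
\item Numbers $\delta_0$ and $L_0$ from Proposition~\ref{form}. We decrease $\delta_0$ so
that $3\delta_0\le\rho(\delta_1)$, with $\rho$ from Lemma~\ref{spectrum}.
\item A number $B$ with $e^{-B/8}\ll\delta_0\delta_1$.
\end{enumerate}
The number $\ve$ is chosen last. A $\delta$-front is \emph{good} if
$\M(t_*,x_*+B)\le\delta_0$. By \eqref{far}, the front in Proposition~\ref{form}(b) is good
whenever
\begin{equation}\label{cleaner}
\M_0\le\delta_0(1+\delta_1)^{-1/2}.
\end{equation}

\begin{prop}\label{alt}
Let $(t_*,x_*)$ be a good front at scale $\la$. Then either \eqref{orth} and \eqref{boot}
hold for all $t\ge t_*$, or there is a later good front at a scale at least
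$(1+\delta_1)\la$.
\end{prop}

\begin{proof}
At time $t_*$ we have $|c-1|+\N^{1/2}\lesssim\delta$. Suppose that the first alternative
fails. Let $t_1$ be the first time at which $|c-1|=4\delta_1$ or $\N=\eta_1^2$. By
\eqref{push}, $c\ge1-C\delta$ on $[t_*,t_1]$. Hence
\begin{equation}\label{exit}
c(t_1)=1+4\delta_1\qquad\text{or}\qquad\N(t_1)=\eta_1^2 .
\end{equation}
Estimate \eqref{push} also gives
\begin{equation}\label{smallF}
\int_{t_*}^{t_1}F\,dt+\sup_{[t_*,t_1]}\int_{y>0}v^2\lesssim\delta_1 .
\end{equation}

\emph{Step 1. Restarting at $t_1$.} On $[t_*,t_1]$ the function $x(t)+C$ is a barrier, and
\eqref{boot} gives the growth hypothesis of Lemma~\ref{tail}. With $x_0=x(t_1)+5B$,
\eqref{T2} gives
\[
\M(t_1,x_0)\le\delta_0+Ce^{-B/2}+C\ve\le(1+\delta_1)\delta_0 .
\]
Moreover, \eqref{boot} and \eqref{front} give
\begin{equation}\label{ref}
\M(t,x(t_1)+1)\le K_0\qquad(t_1-1\le t\le t_1).
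\end{equation}
So $(t_1,x_0)$ satisfies \eqref{clean} and \eqref{cleaner} at scale $(1+\delta_1)\la$. If
Proposition~\ref{form}(b) holds there, we are done. Otherwise, back at scale $\la$,
\[
b(t)=x_0+L_0+(1+\delta_1)(t-t_1)
\]
is a barrier on $[t_1,\infty)$. We show that this is impossible for small $\ve$.

Suppose that it occurs along a sequence $\ve\to0$, with all other constants fixed. Move
$(t_1,x(t_1))$ to the origin. By \eqref{poly} and Lemma~\ref{compact}, a subsequence
converges to a weak solution $w$ of KdV on $[0,\infty)$. By \eqref{T2}, the mass of $w$ to
the right of a fixed translate of $b$ is at most $3\delta_0$. Lemma~\ref{spectrum} gives
\begin{equation}\label{lower}
-\pa_x^2-w(0)\ge-\frac{1+2\delta_1}4 .
\end{equation}

\emph{Step 2. The first case of \eqref{exit}.} Let $\bar c$ be the limit of $c(t_1)$. By
\eqref{orth} and \eqref{boot}, $\int(w(0)-Q^0_{\bar c})Q^0_{\bar c}=0$. The function
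$(Q^0_{\bar c})^{1/2}$ is an eigenfunction of $-\pa_x^2-Q^0_{\bar c}$ with eigenvalue
$-\bar c/4$. Using it in \eqref{lower}, after truncation, gives $\bar c\le1+2\delta_1$. So
the second case of \eqref{exit} holds along the sequence.

\smallskip
\emph{Step 3. The second case of \eqref{exit}.} We use \eqref{lower} to bound the mass
behind the front independently of $B$ and $L_0$. Testing \eqref{lower} with the Lipschitz
function $\Phi_y^{1/2}$ gives $\int\Phi_yw(0)\lesssim1+|y|$. By \eqref{ref} and
\eqref{half}, with the origin shifted by $1$,
\[
\limsup_{\ve\to0}\int_{-1/2}^0\int\chi_yr^2\,dx\,dt\le C(1+y^2)\qquad(y\le0).
\]
Here $C$ does not depend on $\delta_1,\delta,B,L_0$. By \eqref{loop}, the same integrals are
at most $C_{B,L_0}(1+y^2)$ uniformly along the sequence. So we may integrate in $y$ by
dominated convergence.

Let $I'=[\max(t_*,-\frac12),0]$ and $\mu(t)=\int\sech^{1/2}(y/40)\,v^2$. Use the last bound
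on $y<-Y$, and \eqref{smallF} on $y>-Y$. For every $Y\ge1$,
\[
\limsup_{\ve\to0}\int_{I'}\mu\,dt\le Ce^{2Y}\delta_1+Ce^{-Y/100}.
\]
So this quantity is as small as we wish if $\delta_1$ is small.

There is a time in $I'$ at which $\N$ is correspondingly small. If $t_*\in I'$, take $t_*$.
Otherwise choose a time at which $\mu$ is at most its mean, and use
$\N\lesssim\mu+\int_{y>0}v^2$. Now apply Lemma~\ref{kato}(i) to $v$ with $a=\frac1{40}$. By
\eqref{mod}, the terms \eqref{extra} are $O(\mu+\gamma)$. Hence
\[
\N'\le C(\mu+\mu^{8/9}+\gamma)\qquad\text{on }I' .
\]
If $\delta_1$ was chosen small enough in terms of $\eta_1$, it follows that
$\N(t_1)<\eta_1^2$. This is a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{prop}\label{extend}
Let $r$ be the residual of a decomposition of order $J$, and let $0<\beta\le\ve^3$. Then
either $\|r(t)\|_{L^2(x>\beta t)}\to0$, or the decomposition extends to one of order $J+1$
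with $\lim c_{J+1}(t)\ge\beta/4$.
\end{prop}

\begin{proof}
Work at scale $\la_0=\beta/2$. Take $t_0\ge T+1$, and $x_0$ so large that
$\M(t,x_0)\le\delta_0/2$ on $[t_0-1,t_0]$. Apply Proposition~\ref{form}.

In case (a), $b(t)=x_0+L_0+t-t_0$ is a barrier. For $t'\ge t_0$ and $y\ge0$, \eqref{T2}
gives
\[
\limsup_{t\to\infty}\M(t,2t)\le\M(t',b(t')+y)+Ce^{-y/2}+C\int_{t'}^\infty g .
\]
Let $y\to\infty$ and then $t'\to\infty$. This gives the first alternative.

In case (b) there is a good front at a scale at least $\la_0$. Apply
Proposition~\ref{alt} repeatedly. The scale increases by a factor $1+\delta_1$ each time
and is $O(\|u_0\|_2^{4/3})$. So after finitely many steps we find a front for which
\eqref{boot} holds for all later times.

By \eqref{push}, $F$ is integrable at infinity. Also $F\to0$. Indeed, $v$ is bounded in
$H^{1/2}$ and is Lipschitz in time with values in $H^{-6}$, so $F$ is uniformly continuous.
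By \eqref{mod} and Lemma~\ref{gamma}, $|\dot c|+|\dot x-c|^2$ is integrable and tends to
$0$. In particular $c(t)$ converges.

Add $R$ to the decomposition as $R_{J+1}$. The new residual is $r-R$. Up to a constant, the
new function \eqref{G} is bounded by $F+\gamma$, because
\[
\int R_i(r-R)^2\le2\int R_ir^2+2\int R_iR^2 .
\]
The centers separate by Lemma~\ref{gamma}. In the original variables the limiting speed is
at least $(1-\eta_1)\la_0\ge\beta/4$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{TH1} and \ref{TH2}]
Start from the decomposition of order $0$, and let $\beta_k\downarrow0$ with
$\beta_1\le\ve^3$. For each $k$, apply Proposition~\ref{extend} with $\beta=\beta_k$ as
long as its second alternative holds. By \eqref{mass} this stops after finitely many steps.
It leaves a decomposition of order $J_k$ whose residual tends to $0$ in
$L^2(x>\beta_kt)$.

Let $c_j$ be the limiting speeds obtained in this way. The required properties of $x_j$ and
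the bound on the masses follow from \eqref{G} and \eqref{mass}. Given $\beta>0$, choose $k$
with $\beta_k<\beta$. For $j>J_k$, the residual of order $J_k$, translated by $x_j(t)$,
converges weakly to $Q_{c_j}$. Hence $c_j\le\beta_k$. The waves with $c_j<\beta$ tend to $0$
in $L^2(x>\beta t)$, and $Q_{c_j(t)}\to Q_{c_j}$ in $L^2$. This proves \eqref{res}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Multiplying $u$ by a constant, we may assume $f''(0)=6$. Modify $f$ outside a small interval
around $0$ so that Theorem~\ref{TH1} applies. By \eqref{cons}, a solution with small $H^1$
data takes its values in that interval for all times. So do the solitary waves in
\eqref{res}, since their masses are small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Use \eqref{res} with $\beta<\sigma$ at the times $nT$, and translate by $n\sigma T$. We
obtain
\[
u_0-\sum_{c_j\ge\beta}Q_{c_j}\big(\cdot-x_j(nT)+n\sigma T\big)\to0\qquad\text{in }L^2_{loc}.
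\]
Along a subsequence, each center either converges or leaves every bounded set. Since the
centers separate, at most one converges.
\end{proof}

\end{document}
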